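# Integrability of vector fields, Frobenius and varieties with numerically flat tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. We show that: (1) $T_X$ is numerically flat if and only if $X$ is a finite étale quotient of an abelian variety. (2) If $T_X$ is trivial and $p\ge5$, then $X$ is an abelian variety, as conjectured by Li. (3) If $T_X$ is nef, then a finite étale cover of $X$ is a smooth Fano fibration over an abelian variety. We make no assumption of ordinarity, Frobenius splitting or liftability.

Keywords: differential operator, divided powers, Hasse–Schmidt derivation, fundamental group scheme, abelian variety

MSC: 14G17, 14K05, 14L15, 13N10

## Introduction

Let $A$ be an abelian variety of dimension $d$ over $\mathbb F_q$, with Frobenius endomorphism $\varphi$. Translation by a formal curve through the origin is a global Hasse–Schmidt derivation of $\mathcal O_A$, and every global vector field is integrated in this way. Moreover:

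- (a) the tangent bundle is trivial, and so is each graded piece of the sheaf of differential operators;
- (b) $\varphi:A\to A$ is a torsor under a finite group scheme of order $q^d$;
- (c) $\varphi$ is injective on Nori's fundamental group scheme $\varprojlim A[n]$, and its image has index $q^d$.

Over $\mathbb C$, a projective manifold with trivial tangent bundle is an abelian variety, because vector fields can be exponentiated. If the tangent bundle is only numerically flat, Yau's theorem gives an étale cover by an abelian variety (see [DPS]). In characteristic $p$ a global vector field need not be integrable, and for $p=2,3$ there are non-abelian surfaces with trivial tangent bundle, first found by Igusa [Ig1]. This leads to two questions about a smooth projective variety $X$ in characteristic $p$.

- **(Q-1)** If $T_X$ is trivial, or just numerically flat, is $X$ a finite étale quotient of an abelian variety?
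- **(Q-2)** If $T_X$ is trivial and $p\geq5$, is $X$ an abelian variety?

The first question goes back to the work of Mehta and Srinivas [MS], and in this form it is Question 1.8(2) of [KW]. The second is Conjecture 4.1 of Li [Li].

Mehta and Srinivas answered (Q-1) for ordinary varieties with trivial tangent bundle, by lifting to characteristic zero. Ejiri and Yoshikawa [EY] treated Frobenius split varieties with numerically flat tangent bundle. Question (Q-2) is known for ordinary varieties [Li] and for surfaces [Jo]. Rössler and Schröer [RS] answered (Q-1) for liftable varieties with trivial tangent bundle when $p$ is large compared with the dimension. They also showed that, for trivial tangent bundle, a positive answer to (Q-1) gives one to (Q-2).

We prove the following, in every dimension.

- **(A-1)** The answer to (Q-1) is positive for every $p$.
- **(A-2)** The answer to (Q-2) is positive.
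- **(A-3)** The Demailly–Peternell–Schneider structure theorem for varieties with nef tangent bundle holds in characteristic $p$.

We start from the order filtration, whose quotients can be written using Narváez Macarro's description [NM] of the symbols of differential operators as divided powers of derivations, or dually as linear forms on $\operatorname{Sym}\Omega$. This filtration carries numerical flatness from $T_X$ to the bundles of operators that are linear over $q^e$-th powers. Over a finite field this recovers property (c): Frobenius becomes an injective endomorphism of the fundamental group scheme, of finite index, which contracts the identity component. From this contraction we extract a central subgroup, and from the central subgroup an abelian variety acting on an étale cover of $X$.

Several ideas come from elsewhere. The search for a normal subgroup in (2.1.1) adapts an argument of Glöckner and Willis [GW] on totally disconnected contraction groups. Proposition (1.3.1) is in the spirit of [ABETZ]. The semistable lattice in (2.3.1) is produced by Langton's method, applied to crystals as in [ES]; for abelian varieties that proposition is due to Tsuzuki [Ts]. The passage from unit-root companions to finite monodromy is Koshikawa's [Ko].

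One of our inputs, Kedlaya's theorem on crystalline companions [Ke3], is cited from a preprint. It is stated in (1.4.1) and enters only through (2.3.2).

Section 1 collects the tools and studies Frobenius on the fundamental group scheme. Section 2 constructs the central subgroup, proves that it is the Tate module of a $p$-divisible group, controls its monodromy and deduces (A-1)–(A-3). Section 3 contains examples and open questions.

## 1. Notations and preliminaries

Varieties are smooth, projective and geometrically connected over a perfect field $k$ of characteristic $p$. We write $d=\dim X\ge1$. Degrees and semistability refer to slopes for a fixed very ample divisor $H$. The symbol $\equiv$ denotes numerical equivalence.

### 1.1. Numerically flat bundles

A vector bundle is *numerically flat* if it and its dual are nef. We use the following results.

- **(N1)** Numerically flat bundles are stable under duals, tensor products, extensions, kernels and cokernels. Numerical flatness can be tested after a finite surjective pull-back [La2].
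- **(N2)** A bundle is numerically flat if and only if it is strongly semistable and $\mathrm{ch}_1\cdot H^{d-1}=\mathrm{ch}_2\cdot H^{d-2}=0$ [La2, Theorem 4.1 and Proposition 5.1].
- **(N3)** Numerically flat bundles of a given rank form a bounded family [La1, La2]. Over a finite field there are therefore finitely many of each rank.
- **(N4)** If $\Omega_X$ is semistable of degree $0$, every semistable sheaf is strongly semistable [MR, Theorem 2.1]. Tensor products and exterior powers of strongly semistable sheaves are strongly semistable modulo torsion [RR].

**(1.1.1) Lemma.** *Let $k$ be algebraically closed and $T_X$ numerically flat. Then $X$ contains no rational curve, and its Albanese map is smooth and surjective. In particular $\dim\operatorname{Alb}X\le d$, and equality implies that $X$ is an abelian variety.*

*Proof.* The normalization of a rational curve would give a non-zero map from $T_{\mathbb P^1}=\mathcal O(2)$ to a trivial bundle, which is impossible.

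Pull-back of global $1$-forms by the Albanese map is injective [Ig2]. By (N1), a non-zero section of $\Omega_X$ vanishes nowhere. So the cotangent map is injective at every point, and the Albanese map is smooth, hence surjective. Finally, a connected étale cover of an abelian variety is an abelian variety [Mu, §18]. Q.E.D.

**From here to the end of §2.3, $k=\mathbb F_q$, the bundle $T_X$ is numerically flat, and a point $x\in X(k)$ is fixed.** We write $\varphi$ for the $q$-Frobenius of any $k$-scheme. It commutes with all $k$-morphisms.

### 1.2. Symbols and Frobenius

Since $X$ is smooth, the canonical maps
$$\Gamma T_X\xrightarrow{\ \vartheta\ }\operatorname{gr}\operatorname{Diff}_X\xrightarrow{\ \theta\ }(\operatorname{Sym}\Omega_X)^*_{gr}$$
are isomorphisms [NM, §2.3]. In étale coordinates $x_1,\dots,x_d$, the symbols of the Taylor operators $\Delta^{(\alpha)}$ are the divided power monomials. The map $\theta$ sends them to the basis dual to the monomials in the $dx_i$.

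**(1.2.1) Proposition.** *Let $e\geq 1$. The functor $\varphi^e_*$ preserves numerical flatness. For every line bundle $L$, the bundle $L^{-1}\otimes\varphi^{e*}\varphi^e_*L$ is numerically flat.*

*Proof.* Put $Q=q^e$ and let $V$ be a vector bundle. The dual of $\varphi^{e*}\varphi^e_*V$ is the sheaf of operators $V\to\mathcal O_X$ that commute with $Q$-th powers of functions. We filter it by order.

For $V=\mathcal O_X$, a local basis consists of the $\Delta^{(\alpha)}$ with all $\alpha_i<Q$. Under $\theta$, their symbols of degree $l$ span the dual of
$$W_l=\operatorname{coker}\big(\operatorname{Sym}^{l-Q}\Omega_X\otimes\varphi^{e*}\Omega_X\to\operatorname{Sym}^l\Omega_X\big),$$
where the map is $\eta\otimes\varphi^{e*}\omega\mapsto\eta\,\omega^Q$. Hence, for any $V$, the bundle $\varphi^{e*}\varphi^e_*V$ has a finite filtration with quotients $V\otimes W_l$. Each $W_l$ is numerically flat by (N1), and both assertions follow from (N1). Q.E.D.

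### 1.3. The fundamental group scheme

Let $\Pi$ be the Tannaka group at $x$ of the category of numerically flat bundles, and let $\widetilde X\to X$ be the universal pointed $\Pi$-torsor. For each object $V$, (N3) gives $a<b$ with $\varphi^{a*}V\simeq\varphi^{b*}V$. Then $\varphi^{a*}V$ is trivialized by a finite étale cover [LS]. So $\Pi$ is profinite and coincides with Nori's group scheme [No].

We write $\Pi^0$ for the identity component and $\Pi^{et}=\Pi/\Pi^0$. Then $\Pi^{et}(\bar k)=\pi_1(X_{\bar k},x)$.

"Subgroup" means closed subgroup scheme. The index of $S_1$ in $S$ is $[S:S_1]=\dim_k\mathcal O(S)^{S_1}$. We use the following elementary facts.

1. Every subgroup is stable under $\varphi$. Pull-back of bundles by $\varphi$ corresponds to composing representations with $\varphi:\Pi\to\Pi$.
2. The endomorphism $\varphi$ is an automorphism of $\Pi^{et}$, and a power of it kills any given finite connected group scheme. Hence $\Pi^0\cap\varphi^e\Pi=\varphi^e\Pi^0$ and $\bigcap_e\varphi^e\Pi^0=1$.
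3. Let $(S_i)$ be a filtered decreasing family of subgroups of a profinite group scheme $S$. In each finite quotient of $S$, the image of $S_i$ is eventually the image of $\bigcap S_i$. Consequently $[S:\bigcap S_i]=\sup_i[S:S_i]$.

**(1.3.1) Proposition.** *The morphism $\varphi:\Pi\to\Pi$ is a closed immersion, and $\varphi:\widetilde X\to\widetilde X$ is an isomorphism. We have $[\Pi:\varphi\Pi]=[\Pi^0:\varphi\Pi^0]=q^d$, and $[S:\varphi S]\le q^d$ for every subgroup $S$.*

*Proof.* Every numerically flat $V$ is a quotient of $\varphi^*(\varphi_*V)$, and $\varphi_*V$ is numerically flat by (1.2.1). So $\varphi$ is a closed immersion [DM, Proposition 2.21(b)].

The functor $\varphi_*$ is right adjoint to $\varphi^*$, so it corresponds to induction from $\varphi\Pi$ to $\Pi$. In particular, the algebra $\varphi_*\mathcal O_X$ corresponds to $\mathcal O(\Pi)^{\varphi\Pi}$. Thus the index is $q^d$, and Frobenius induces an isomorphism
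$$X=\widetilde X/\Pi\longrightarrow\widetilde X/\varphi\Pi .$$
The Frobenius of $\widetilde X$ is a morphism of torsors above this isomorphism, equivariant for $\Pi\simeq\varphi\Pi$. So it is an isomorphism. The equality of the two indices follows from fact 2.

If $S$ has finite index, then
$$[\Pi:S][S:\varphi S]=[\Pi:\varphi\Pi][\varphi\Pi:\varphi S]$$
gives $[S:\varphi S]=q^d$. An arbitrary $S$ is a filtered intersection of subgroups $S_i$ of finite index. Then $\varphi S=\bigcap\varphi S_i$, and fact 3 gives
$$[S:\varphi S]=\sup_i\,[S:S\cap\varphi S_i]\le\sup_i\,[S_i:\varphi S_i]=q^d.$$
Q.E.D.

Since $\varphi$ is injective on $\Pi$, *every finite connected subgroup of $\Pi$ is trivial*.

### 1.4. $F$-isocrystals

Since $X$ is proper, convergent and overconvergent $F$-isocrystals on $X$ coincide. We recall three facts; see [Ke1, §§3–4].

- **(I1)** Continuous $p$-adic representations of $\pi_1(X)$ are equivalent to unit-root $F$-isocrystals (Katz, Crew).
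- **(I2)** The locus where the Newton polygon differs from the generic one is closed and of pure codimension $1$ (Grothendieck–Katz, de Jong–Oort).
- **(I3)** An $F$-isocrystal with constant Newton polygon has a unique slope filtration with isoclinic quotients (Katz).

**(1.4.1) Theorem** ([Ke3, Theorem 0.1.1]). *Let $\mathcal E$ be an irreducible overconvergent $F$-isocrystal with $\overline{\mathbb Q}_p$-coefficients on a smooth variety over a finite field. Assume that its determinant has finite order. Then:*

1. *The characteristic polynomials $P_y$ of Frobenius at the closed points $y$ have coefficients in a single number field $\mathbb E$.*
2. *Their roots have absolute value $1$ at all archimedean places and at all finite places not above $p$.*
3. *For each place of $\mathbb E$ above $p$, there is an irreducible overconvergent $F$-isocrystal with determinant of finite order whose characteristic polynomials are the $P_y$, read at that place.*

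Parts 1 and 2, and part 3 for curves, are in [Ab], [AE] and [Ke2].

## 2. Main results

### 2.1. Central subgroups of $\Pi^0$

**(2.1.1) Proposition.** *Let $K\ne1$ be a connected normal subgroup of $\Pi$ such that $K\cap\varphi^e\Pi=\varphi^eK$ for all $e$. Then $K$ contains a subgroup $N\neq1$ that is normal in $\Pi$ and central in $\Pi^0$.*

*Proof.* Let $U_e$ be the kernel of the action of $\Pi$ on the finite scheme $\Pi/\varphi^e\Pi$. It has finite index, and it is the largest normal subgroup of $\Pi$ contained in $\varphi^e\Pi$. By hypothesis, there is a subgroup $K_e\subset K$ with
$$\varphi^eK_e=K\cap U_e .$$
It has finite index in $K$, and it is the largest subgroup $S\subset K$ such that $\varphi^eS$ is normal in $\Pi$.

If $\varphi^{e+1}S$ is normal in $\Pi$, it is normal in $\varphi\Pi$, and so $\varphi^eS$ is normal in $\Pi$. Hence $K_{e+1}\subset K_e$. Put $N=\bigcap_eK_e$. For every $e$, the subgroup $\varphi^eN=\bigcap_{n\ge e}\varphi^eK_n$ is normal in $\Pi$.

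We first show that $N\ne1$. Suppose that $N=1$. By (1.3.1), $\varphi K$ has finite index in $K$, so it contains the kernel of a finite quotient of $K$. By fact 3 of §1.3, there is an $e$ with $K_e\subset\varphi K$. Write $K_e=\varphi S$ with $S\subset K$. Since $\varphi^{e+1}S$ is normal in $\Pi$, we have $S\subset K_{e+1}\subset K_e$. Therefore
$$K_e\subset\varphi K_e\subset\varphi^2K_e\subset\cdots .$$
So $K_e\subset\bigcap_n\varphi^n\Pi^0=1$. Then $K$ is finite, hence trivial, a contradiction.

We now show that $N$ is central in $\Pi^0$. Fix $e$. Conjugation makes
$$M_n=\mathcal O(\varphi^nN/\varphi^{n+e}N),\qquad n\ge0,$$
into representations of $\Pi$, all of dimension $[N:\varphi^eN]\le q^{ed}$. The isomorphism
$$\varphi:\varphi^nN/\varphi^{n+e}N\longrightarrow\varphi^{n+1}N/\varphi^{n+e+1}N$$
turns conjugation by $g$ into conjugation by $\varphi(g)$. Hence $M_n\simeq\varphi^*M_{n+1}$.

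By (N3), a single representation $M$ occurs infinitely often among the $M_n$. So $M_0\simeq\varphi^{n*}M$ for arbitrarily large $n$. The image of $\Pi^0$ in $\mathrm{GL}(M)$ is finite and connected, so it is killed by $\varphi^n$ for large $n$. Thus $\Pi^0$ acts trivially on $M_0$, that is, on $N/\varphi^eN$. This holds for every $e$, and $\bigcap_e\varphi^eN=1$. Q.E.D.

### 2.2. Absence of torsion

In this subsection we use the polarization, through a variant of Mumford's theta groups.

**(2.2.1) Proposition.** *A connected commutative normal subgroup $N$ of $\Pi$ that is killed by $p$ is trivial.*

*Proof.* Fix an ample line bundle $L$ and an integer $e\geq1$. Put $V=\varphi^e_*L$ and $r=\operatorname{rk}V$. By (1.2.1) and (N1), the algebra $\mathcal End\,V$ is numerically flat. It therefore defines a homomorphism $\Pi\to\mathrm{PGL}(V_x)$, and the bundle of projective frames of $V$ is induced from $\widetilde X$.

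Let
$$\Pi'=\Pi\times_{\mathrm{PGL}(V_x)}\mathrm{GL}(V_x),$$
a central extension of $\Pi$ by $\mathbb G_m$. For a subgroup $S\subset\Pi$, let $S'$ be its preimage in $\Pi'$. Pulling back the frame bundle of $V$ gives a $\Pi'$-torsor $\widetilde X'\to X$ with $\widetilde X'/\mathbb G_m=\widetilde X$. The bundle $V$ is associated with the standard representation of $\Pi'$. A character of $S'$ has *weight* $w$ if it restricts to $t\mapsto t^w$ on $\mathbb G_m$.

The canonical surjection $\varphi^{e*}V\to L$ defines a subbundle
$$\mathcal Hom(L,\varphi^{e*}V)\subset\mathcal End(\varphi^{e*}V),$$
which is numerically flat by (1.2.1). Its fiber at $x$ is thus stable under $\varphi^e\Pi$. This fiber consists of the endomorphisms that kill the hyperplane $\ker(V_x\to L_x)$. So $(\varphi^e\Pi)'$ preserves the hyperplane, and it acts on $L_x$ by a character of weight $1$. The kernel $\Sigma$ of this character maps isomorphically onto $\varphi^e\Pi$.

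Put $S=N\cdot\varphi^e\Pi$, so that $S'=N'\cdot\Sigma$. For $z,w\in N'$, both $z^p$ and $[w,z]$ lie in the central subgroup $\mathbb G_m$, and $[w,z]^p=1$. We have
$$(zw)^{p^2}=z^{p^2}w^{p^2}[w,z]^{p^2(p^2-1)/2}=z^{p^2}w^{p^2},$$
also when $p=2$. So $z\mapsto z^{p^2}$ is a character of $N'$. It is invariant under conjugation by $\Pi'$, since its values are central. It is trivial on $N'\cap\Sigma$, which embeds in $N$. It therefore extends to a character $\chi$ of $S'$ that is trivial on $\Sigma$ and has weight $p^2$.

Let $Y=\widetilde X/S$, a finite cover of $X$. Let $M$ be the line bundle on $Y$ associated with $\chi$ and the $S'$-torsor $\widetilde X'\to Y$. The character $\chi^r\det^{-p^2}$ has weight $0$. It thus comes from the profinite group scheme $S$ and has finite order. Hence
$$r\,c_1(M)\equiv p^2c_1(V_Y).$$

By (1.3.1), $\varphi^e:X\to X$ factors through a finite flat morphism
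$$\psi:X\simeq\widetilde X/\varphi^e\Pi\longrightarrow Y$$
of degree $[N:N\cap\varphi^e\Pi]$. By (1.2.1), $c_1(\varphi^{e*}V)\equiv r\,c_1(L)$. So $\psi^*c_1(M)\equiv p^2c_1(L)$, and
$$p^{2d}\,(L^d)=[N:N\cap\varphi^e\Pi]\cdot(M^d).$$
Since $(M^d)$ is an integer, these indices are bounded independently of $e$. But $\bigcap_e(N\cap\varphi^e\Pi)=1$. So $N$ is finite, hence trivial. Q.E.D.

**(2.2.2) Corollary.** *Every connected commutative normal subgroup $N$ of $\Pi$ is the Tate module of a $p$-divisible group. In particular, $\operatorname{End}(N_{\bar k})$ is a free $\mathbb Z_p$-module of finite rank.*

*Proof.* We work in the abelian category of commutative affine group schemes. By (2.2.1), $N[p]=1$. Put $C=N/pN$. Since $\varphi$ is injective on $N$, the snake lemma gives an exact sequence
$$0\to C[\varphi^e]\to N/\varphi^eN\xrightarrow{\ p\ }N/\varphi^eN\to C/\varphi^eC\to0 .$$
The middle terms are finite by (1.3.1). So $C[\varphi^e]$ and $C/\varphi^eC$ are finite of the same order.

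Now
$$C[\varphi^{e+1}]/C[\varphi^e]\simeq C[\varphi]\cap\varphi^eC .$$
This is trivial for large $e$, because $C[\varphi]$ is finite and $\bigcap_e\varphi^eC=1$. Hence the order of $C/\varphi^eC$ is bounded, and $C$ is finite.

The groups $N/p^nN$, embedded in one another by multiplication by $p$, thus form a $p$-divisible group. Every finite quotient of $N$ is killed by a power of $p$, so $N=\varprojlim N/p^nN$. The last assertion is the corresponding standard fact for $p$-divisible groups. Q.E.D.

### 2.3. Monodromy

**(2.3.1) Proposition.** *Every convergent $F$-isocrystal on $X$ has constant Newton polygon.*

*Proof.* We may forget the coefficients and pass to $\bar k$. Put $W=W(\bar k)$, and let $F$ be the absolute Frobenius. The isocrystal is represented by a *lattice*: a coherent $p$-torsion free crystal $E$ on $X/W$ (see [ES]). The Frobenius structure is an isomorphism $\Phi:F^*E[1/p]\to E[1/p]$.

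Locally, $E$ is a coherent module with connection on a smooth formal lift of $X$. After replacing $E$ by its double dual, we may assume that $E_0=E/pE$ is torsion free. We call an open set *big* if its complement has codimension at least $2$.

*Step 1. If a torsion free sheaf $B$ is, on a big open set $U$, the reduction of a locally free crystal on $U/W_n$, then $p^n$ divides $\deg B$.*

Restrict the determinant of the crystal to a smooth complete intersection curve in $U$ of class $H^{d-1}$, and lift the curve to $W_n$. We obtain a line bundle with a connection on the lifted curve. Its first Chern class in $H^1(\Omega^1)=W_n$ vanishes, and this class is its degree. In particular, $\deg E_0=0$ for every lattice with torsion free reduction.

*Step 2. There is a lattice with $E_0$ semistable.*

Suppose not. Let $B\subset E_0$ be the maximal destabilizing subsheaf. By (N4), the maximal slope of $(E_0/B)\otimes\Omega_X$ equals that of $E_0/B$, which is smaller than $\mu(B)$. So the $\mathcal O_X$-linear map $B\to(E_0/B)\otimes\Omega_X$ induced by the connection is zero. The preimage of $B$ in $E$ is therefore a new lattice.

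Iterating, we get lattices $E^n$, destabilizing subsheaves $B^n\subset E^n_0$ and exact sequences
$$0\to E_0^n/B^n\to E_0^{n+1}\to B^n\to0 .$$
These show that all $E^n_0$ are torsion free. They also show that $0<\mu(B^{n+1})\le\mu(B^n)$, and that equality forces $B^{n+1}\to B^n$ to be injective. So the slopes stabilize, and then so do the ranks. After renumbering, every map $B^{n+1}\to B^n$ is an isomorphism on a big open set.

By induction on $n$, locally on a big open set there is a basis $(b,c)$ of $E^0$ such that $b$ lifts a basis of $B^0$ and $(b,p^nc)$ is a basis of $E^n$. Indeed, $B^n$ is complementary to the span of $p^nc$ in $E_0^n$. So it is spanned by some $b'$ obtained by adding combinations of $p^nc$ to $b$, and then $(b',p^{n+1}c)$ is a basis of $E^{n+1}$.

Thus, on a big open set, $E^n/p^nE^0$ is a locally free crystal over $W_n$ lifting $B^0$. By Step 1, $p^n$ divides $\deg B^0$ for every $n$. This contradicts $\deg B^0>0$.

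*Step 3. Conclusion.*

Take $E$ as in Step 2, and restrict to the big open set where it is locally free. For $j,n\ge1$ with $j\le\operatorname{rk}E$, write $\bigwedge^j\Phi^n=p^a\Psi$, with $\Psi$ integral and non-zero modulo $p$. The reduction of $\Psi$ is a non-zero map
$$F^{n*}{\textstyle\bigwedge^j}E_0\longrightarrow{\textstyle\bigwedge^j}E_0 .$$
By (N4), both sides are semistable of degree $0$, so this map cannot vanish along a divisor.

Hence the sum of the $j$ smallest Hodge slopes of $\Phi^n$ equals $a$, both at the generic point and at every point of codimension $1$. The Newton polygon is the limit of $1/n$ times the Hodge polygon of $\Phi^n$ [Ka, Corollary 1.4.4]. It is therefore constant in codimension $1$, and constant everywhere by (I2). Q.E.D.

**(2.3.2) Theorem.** *Let $\rho:\pi_1(X,x)\to\mathrm{GL}_r(\overline{\mathbb Q}_p)$ be continuous and irreducible. Then $\rho(\pi_1(X_{\bar k},x))$ is finite.*

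*Proof.* By [KL], $\det\rho$ has finite order on $\pi_1(X_{\bar k},x)$. After twisting by a character of $\operatorname{Gal}(\bar k/k)$, we may assume that $\det\rho$ has finite order. Apply (1.4.1) to the $F$-isocrystal attached to $\rho$ by (I1).

Each companion in part 3 of (1.4.1) has constant Newton polygon by (2.3.1). Being irreducible, it is isoclinic by (I3). Its determinant has finite order, so it is unit-root.

The Frobenius eigenvalues of $\rho$ therefore have absolute value $1$ at every place, and so they are roots of unity. They have degree at most $r$ over $\mathbb E$, so they lie in a finite set. By Chebotarev's theorem and continuity, $\operatorname{tr}\rho$ takes finitely many values. An irreducible linear group with finitely many traces is finite, by Burnside's theorem. Q.E.D.

### 2.4. The structure theorem

**(2.4.1) Theorem.** *Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. The following are equivalent:*

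- *(a) $T_X$ is numerically flat.*
- *(b) $T_X$ is semistable and $\mathrm{ch}_1(T_X)\cdot H^{d-1}=\mathrm{ch}_2(T_X)\cdot H^{d-2}=0$.*
- *(c) There is a finite étale cover of $X$ by an abelian variety.*

*Proof.* (a) $\Leftrightarrow$ (b) follows from (N2) and (N4), and (c) $\Rightarrow$ (a) follows from (N1). We prove (a) $\Rightarrow$ (c), first for $k=\overline{\mathbb F}_p$.

By (1.1.1), we may replace $X$ by a connected étale cover whose Albanese variety $A$ has the largest possible dimension $g$. We must show that $g=d$. Suppose that $g<d$. Descend $X$, a point $x$ and the pointed Albanese map $X\to A$ to a finite field. From now until Step 4, $k$ denotes this field $\mathbb F_q$.

*Step 1. A central subgroup.* Let $\Pi_A$ and $\widetilde A$ be the fundamental group scheme and the universal torsor of $A$. Proposition (1.3.1) applies to $A$; its conclusions are trivial if $g=0$. Put
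$$K=\ker(\Pi\to\Pi_A\times\Pi^{et}).$$
This is a connected normal subgroup. Since $\varphi$ is injective on $\Pi_A\times\Pi^{et}$, we have $K\cap\varphi^e\Pi=\varphi^eK$.

If $K$ were trivial, $\Pi^0$ would be a subgroup of $\Pi_A$, and (1.3.1) would give
$$q^d=[\Pi^0:\varphi\Pi^0]\le q^g .$$
So $K\ne1$. By (2.1.1), there is a subgroup $1\neq N\subset K$, normal in $\Pi$ and central in $\Pi^0$. By (2.2.2), $\Lambda=\operatorname{End}(N_{\bar k})$ is a non-zero free $\mathbb Z_p$-module of finite rank.

*Step 2. Killing the monodromy.* Conjugation on $N$ factors through $\Pi^{et}$. The group
$$\pi_1(X,x)=\Pi^{et}(\bar k)\rtimes\operatorname{Gal}(\bar k/k)$$
therefore acts on $\Lambda$ by $(\gamma,\sigma)\cdot u=\gamma\circ\sigma(u)$. This action is continuous, because the finite set $\Lambda/p^n\Lambda$ embeds in the endomorphisms of the finite group scheme $(N/p^nN)_{\bar k}$.

Apply (2.3.2) to an irreducible subrepresentation of $\Lambda\otimes\overline{\mathbb Q}_p$. We find an open subgroup of $\Pi^{et}(\bar k)$ with a non-zero invariant vector, and hence with a non-zero invariant $u\in\Lambda$. After shrinking it, we may assume that this open subgroup comes from the kernel of a finite quotient of $\Pi^{et}$. Let $\Pi_1\subset\Pi$ be the preimage of that kernel, and put
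$$N_1=u(N_{\bar k}),\qquad X_1=\widetilde X/\Pi_1 .$$
Then $X_1$ is a geometrically connected étale cover of $X$, and $N_1$ is central in $\Pi_{1,\bar k}$. The group scheme $N_1$ is connected, non-trivial and without $p$-torsion, so it is infinite.

*Step 3. Integration.* By (1.3.1), $\varphi^e$ induces isomorphisms
$$X_1\simeq\widetilde X/\varphi^e\Pi_1,\qquad A\simeq\widetilde A/\varphi^e\Pi_A .$$
They are compatible with the maps $X_1\to A$ and $\widetilde X\to\widetilde A$.

We now extend scalars to $\bar k$. Being central in $\Pi_1$, the group $N_1$ acts on $\widetilde X/\varphi^e\Pi_1$, with kernel $N_1\cap\varphi^e\Pi_1$. Since $N_1\subset K$, this action preserves the map to $A$. So the group scheme $G$ of automorphisms of $X_1$ over $A$ contains a copy of the finite connected group scheme
$$N_1/(N_1\cap\varphi^e\Pi_1)$$
for every $e$. The orders of these groups are unbounded, because $N_1$ is infinite and $\bigcap_e(N_1\cap\varphi^e\Pi_1)=1$. Since $G^0$ is of finite type, it has positive dimension.

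Let $B=G^0_{\rm red}$. By (1.1.1), $X_1$ has no rational curve, so $B$ contains neither $\mathbb G_a$ nor $\mathbb G_m$. By Chevalley's theorem, $B$ is an abelian variety. Let $o:B\to X_1$ be a non-constant orbit map.

By the maximality of $g$, the surjection $\operatorname{Alb}X_1\to A$ is an isogeny. So the composite $B\to X_1\to\operatorname{Alb}X_1$ is constant, and $o^*$ kills $\operatorname{Pic}^0(X_1)(\bar k)$. Let $L$ be ample on $X_1$. For every $b\in B(\bar k)$ we obtain
$$t_b^*o^*L\otimes o^*L^{-1}\simeq o^*(b^*L\otimes L^{-1})\simeq\mathcal O_B .$$
Thus $o^*L$ is numerically trivial [Mu, §8]. This is impossible, since $o$ is non-constant. Hence $g=d$, and $X$ is an abelian variety by (1.1.1).

*Step 4. Arbitrary algebraically closed $k$.* Spread $(X,H)$ out to a smooth projective family $\mathcal X\to S$, where $S$ is a smooth integral affine $\mathbb F_p$-scheme with function field contained in $k$. Slope semistability is an open condition and intersection numbers are constant in families. So (b) holds for the geometric fiber at some closed point $s$. By the case already proved, this fiber has an étale cover by an abelian variety.

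Let $R$ be the strict henselization of $S$ at $s$. The cover extends to a finite étale cover $\mathcal Y\to\mathcal X_R$, and the origin lifts to a section of the smooth projective $R$-scheme $\mathcal Y$. By [GIT, Theorem 6.14], $\mathcal Y$ is an abelian scheme. The ring $R$ is a domain whose fraction field is algebraic over the function field of $S$, so it embeds in $k$ over $S$. Then $\mathcal Y_k\to X$ is the required cover. Q.E.D.

The deduction of the next result from (2.4.1) is due to Rössler and Schröer [RS]. We include the short argument.

**(2.4.2) Corollary.** *Let $X$ be a smooth projective variety with trivial tangent bundle over an algebraically closed field of characteristic $p\ge5$. Then $X$ is an abelian variety.*

*Proof.* Taking a Galois closure in (2.4.1), write $X=B/G$, where $B$ is an abelian variety and the finite group $G$ acts freely. A basis of $T_X$ pulls back to a $G$-invariant basis of $H^0(B,T_B)$. So the linear parts of the elements of $G$ act trivially on $\operatorname{Lie}B$.

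Suppose that some linear part is non-trivial. Then one of them, $\sigma$, has prime order $\ell$. Let $B'=(\sigma-1)B$, of dimension $h>0$. On $B'$ we have
$$1+\sigma+\dots+\sigma^{\ell-1}=0,$$
and differentiating gives $\ell=p$. In $\mathbb Z[\zeta_p]$, the element $(\zeta_p-1)^{p-1}$ is $p$ times a unit. So $\sigma-1$ has degree $p^{2h/(p-1)}$ on $B'$.

On the other hand, $\sigma-1$ has zero differential, so it kills the Frobenius kernel of $B'$, which has order $p^h$. Hence $p-1\le2$, a contradiction. So $G$ acts by translations. Q.E.D.

**(2.4.3) Corollary.** *Let $X$ be a smooth projective variety with nef tangent bundle over an algebraically closed field of characteristic $p>0$. Then some finite étale cover of $X$ has a smooth morphism onto an abelian variety whose fibers are Fano varieties with nef tangent bundle.*

*Proof.* By [KW, Theorem 1.7], there is a smooth contraction $X\to M$ whose fibers are Fano varieties with nef tangent bundle, and such that $T_M$ is numerically flat. Pull it back along the cover of $M$ given by (2.4.1). Q.E.D.

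**(2.4.4) Remark.** Step 2 in the proof of (2.4.1) is immediate when $\pi_1(X_{\bar k})$ is finite. So the following consequence does not use §1.4 or §2.3: a positive-dimensional variety over $\overline{\mathbb F}_p$ with numerically flat tangent bundle has infinite étale fundamental group.

## 3. Examples and questions

### 3.1. Examples

**(3.1.1) Example.** The bound in (2.4.2) is sharp. Let $E$ be an elliptic curve with an automorphism $\sigma$ of order $p$ that acts trivially on $\operatorname{Lie}E$. For $p=2$ take $\sigma=-1$. For $p=3$ take the curve $y^2=x^3-x$ and $\sigma(x,y)=(x+1,y)$.

Let $\tau$ be translation by a point of order $p$ on an ordinary elliptic curve $E'$. The surface $(E\times E')/\langle(\sigma,\tau)\rangle$, of the type found by Igusa, has trivial tangent bundle and is not an abelian variety.

**(3.1.2) Example.** Proposition (2.1.1) does not follow from (1.3.1) alone. For $p$ odd, consider
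$$\varprojlim_e\ \mathrm{SL}_2[\varphi^e],$$
with Frobenius as transition map. On this connected profinite group scheme, $\varphi$ is injective with image of index $q^3$, but the center is trivial. It has infinitely many representations of dimension $2$, so (N3) rules it out as a fundamental group scheme.

### 3.2. Questions

Projectivity was used in (N3), in (2.2.1) and in (2.3.1), whereas [RS] considers proper varieties.

**(3.2.1) Question.** Does (2.4.2) hold for smooth proper varieties?

**(3.2.2) Question.** Can Step 2 of (2.4.1) be proved without companions, using only the $p$-divisible group attached to $N$ and the polarization?

## References

[Ab] T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, J. Amer. Math. Soc. 31 (2018).

[ABETZ] M. Antei, I. Biswas, M. Emsalem, F. Tonini, L. Zhang, Nori fundamental gerbe of essentially finite covers and Galois closure of towers of torsors, Selecta Math. 25 (2019).

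[AE] T. Abe, H. Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, Ann. Sci. ÉNS 52 (2019).

[DM] P. Deligne, J. Milne, Tannakian categories, Lecture Notes in Math. 900, 1982.

[DPS] J.-P. Demailly, T. Peternell, M. Schneider, Compact complex manifolds with numerically effective tangent bundles, J. Algebraic Geom. 3 (1994).

[ES] H. Esnault, A. Shiho, Convergent isocrystals on simply connected varieties, Ann. Inst. Fourier 68 (2018).

[EY] S. Ejiri, S. Yoshikawa, Varieties in positive characteristic with numerically flat log cotangent bundle, arXiv:2303.09894.

[GIT] D. Mumford, J. Fogarty, F. Kirwan, Geometric invariant theory, 3rd ed., Springer, 1994.

[GW] H. Glöckner, G. Willis, Classification of the simple factors appearing in composition series of totally disconnected contraction groups, J. Reine Angew. Math. 643 (2010).

[Ig1] J. Igusa, On some problems in abstract algebraic geometry, Proc. Nat. Acad. Sci. USA 41 (1955).

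[Ig2] J. Igusa, A fundamental inequality in the theory of Picard varieties, Proc. Nat. Acad. Sci. USA 41 (1955).

[Jo] K. Joshi, On varieties with trivial tangent bundle, arXiv:1603.09413.

[Ka] N. Katz, Slope filtration of $F$-crystals, Astérisque 63 (1979).

[Ke1] K. Kedlaya, Notes on isocrystals, J. Number Theory 237 (2022).

[Ke2] K. Kedlaya, Étale and crystalline companions, I, Épijournal Géom. Algébrique 6 (2022).

[Ke3] K. Kedlaya, Étale and crystalline companions, II, arXiv:2008.13053, version of March 2026.

[KL] N. Katz, S. Lang, Finiteness theorems in geometric classfield theory, Enseign. Math. 27 (1981).

[Ko] T. Koshikawa, Overconvergent unit-root $F$-isocrystals and isotriviality, Math. Res. Lett. 24 (2017).

[KW] A. Kanemitsu, K. Watanabe, Projective varieties with nef tangent bundle in positive characteristic, Compositio Math. 159 (2023); numbering as in arXiv:2012.09419.

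[La1] A. Langer, Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004).

[La2] A. Langer, On the S-fundamental group scheme, Ann. Inst. Fourier 61 (2011).

[Li] K.-Z. Li, Differential operators and automorphism schemes, Sci. China Math. 53 (2010).

[LS] H. Lange, U. Stuhler, Vektorbündel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe, Math. Z. 156 (1977).

[MR] V. Mehta, A. Ramanathan, Homogeneous bundles in characteristic $p$, Lecture Notes in Math. 997, 1983.

[MS] V. Mehta, V. Srinivas, Varieties in positive characteristic with trivial tangent bundle, Compositio Math. 64 (1987).

[Mu] D. Mumford, Abelian varieties, Oxford University Press, 1970.

[NM] L. Narváez Macarro, Hasse–Schmidt derivations, divided powers and differential smoothness, Ann. Inst. Fourier 59 (2009).

[No] M. Nori, The fundamental group-scheme, Proc. Indian Acad. Sci. Math. Sci. 91 (1982).

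[RR] S. Ramanan, A. Ramanathan, Some remarks on the instability flag, Tôhoku Math. J. 36 (1984).

[RS] D. Rössler, S. Schröer, Varieties with free tangent sheaves, arXiv:2503.12585.

[Ts] N. Tsuzuki, Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves, arXiv:1704.00856.
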